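\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\BB{\mathbb B}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\pt{\partial}
\def\loc{\mathrm{loc}}
\def\df{\mathrm{df}}
\def\les{\lesssim}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global attraction for the Maxwell--Schr\"odinger system]
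{Trapped charges in the Maxwell--Schr\"odinger system, rigidity of radiationless solutions and global attraction to stationary orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Maxwell--Schr\"odinger system, without ultraviolet cutoff, in a confining potential which may contain Coulomb nuclei. We prove that for Baire-generic external potentials, every finite energy solution converges to a single stationary orbit as $t\to+\infty$, and likewise as $t\to-\infty$. The charge and the energy are arbitrary, and no symmetry is assumed. The wave function converges modulo its phase in $H^r(\R^3)$ for every $r<1$. For confined matter and in this topology, this proves Komech's conjecture on Bohr's transitions between stationary orbits. The result resembles the radiative relaxation which Chen and Mezher found for trapped bosons in a weak coupling limit. The proof rests on a rigidity theorem: in a generic trap, every solution which does not radiate is stationary.
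\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of a charged matter wave $\psi$ which is held in a trap and interacts with its own electromagnetic field $F=(E,B)$. In the Coulomb gauge, the dynamics on $\R\times\R^3$ is given by the Maxwell--Schr\"odinger system
\begin{align}
 i\pt_t\psi&=(-D^2+V+\Phi)\psi,\qquad D:=\nabla-i(A+\cA),\label{eq:S}\\
 \pt_tE&=\curl B-j,\qquad \dv A=0,\label{eq:M}
\end{align}
where
\[
 \rho=|\psi|^2,\quad j=2\im(\bar\psi D\psi),\quad
 \Phi=\frac1{4\pi|x|}*\rho,\quad E=-\pt_tA-\nabla\Phi,\quad B=\curl A.
\]
The external potentials $V$ and $\cA$ are static and satisfy Assumption~\ref{asm} below. The charge and the energy are
\[
 m=\|\psi\|_2^2,\qquad
 \cE=\|D\psi\|_2^2+\int V\rho\,dx+\frac12\|E\|_2^2+\frac12\|B\|_2^2 .
\]
The coupling constant has been absorbed into $m$, which is arbitrary. A \emph{stationary orbit} is a finite energy solution of the form $(\psi,A)=(e^{-i\mu t}\phi(x),A_*(x))$ with $\mu\in\R$.

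Komech has conjectured that every finite energy solution approaches a stationary orbit at both ends of time,
\begin{equation}\label{eq:conj}
 (\psi(t),A(t))\sim(e^{-i\mu_\pm t}\phi_\pm,A_\pm),\qquad t\to\pm\infty .
\end{equation}
This would give a dynamical meaning to Bohr's quantum jumps. It is the motivating case of his general conjecture on attractors of generic Hamiltonian equations with a symmetry group, and it is stated as an open problem in \cite[Sections 2 and 3]{K} and \cite[Section 6]{CKK}. We prove it for generic traps, in the precise sense of Theorem~\ref{thm:main}.

\subsection{The relaxation mechanism}

A similar relaxation appears in the work of Chen and Mezher \cite{CM} on trapped bosons coupled to a scalar field. There, the trap retains all of the mass, while the beats between trap modes radiate energy on the resonance spheres $|\xi|=|E_k-E_{k'}|$. In a weak coupling limit, this yields a nonlinear cascade, whose relaxation they deduce from three facts: the Fermi Golden Rule flux is integrable in time, the rates are positive, and the mass is tight in the trap spectrum.

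We work at fixed coupling, where there is no effective equation for the modes. Call $Z:\R\times\R^3\to\R^3$ a \emph{test wave} if it solves $\Box Z=(\pt_t^2-\Delta)Z=0$ with $C_c^\infty$ Cauchy data. The incoming and outgoing radiation of a solution is measured by
\begin{equation}\label{eq:Omega}
 \Omega^\pm(Z):=\lim_{t\to\pm\infty}\Omega(t,Z),\qquad
 \Omega(t,Z):=-\int\big(E\cdot\curl Z+B\cdot\pt_tZ\big)(t,x)\,dx .
\end{equation}
In the terminology of \cite{AFO}, a solution is \emph{radiationless} if $\Omega^+=\Omega^-=0$. Tightness shows that the time translates of a solution have limit points with the same charge. Finiteness of the radiated energy shows that these are radiationless. The counterpart of the positivity of the rates is then the assertion that radiationless solutions are stationary. This assertion is the main difficulty.

\subsection{Nonradiating sources and perforated traps}

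Maxwell's equations have many nonradiating oscillating sources. Since the solutions are large and infinitely many modes are present, we cannot exclude such sources by a perturbative expansion. We use the geometry of the trap instead.

We place a high wall at $|x|=5R$, with $R$ large. We also expel the matter from finitely many thin radial channels which reach from the wall to $|x|=R$. In the hard wall limit, the field of a radiationless solution is static outside the wall. By Holmgren's theorem it is static in the channels as well, however thin they are.

We then shrink the channels to line segments. The wave function lies in $H^1$ and does not detect a segment. The electric field, after averaging in time, lies in $W^{1,3}$ and has a trace on each segment. Hence the channels disappear from the Schr\"odinger equation, while the condition $\pt_tE=0$ remains. When the segments become dense, the field is static in the whole shell $R<|x|<5R$.

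A unique continuation theorem for the coupled system carries this information to the center. It has to be proved at the level of the energy, and for this we show that a solution which is stationary in a shell gains regularity inside. Finally, Baire's theorem passes from these special traps to generic ones.

\subsection{Main results}

We write $\BB_R=\{|x|<R\}$. The subscript $\df$ denotes real divergence free vector fields.

\begin{assumption}\label{asm}
The electric potential is $V=U+W$, where the following hold.
\begin{itemize}
\item[\textbf{(H1)}] \textbf{Background potential:} $U$ is fixed, and
\[
 U(x)=U_0(x)-\sum_l\frac{\kappa_l}{|x-y_l|},\qquad U_0\in C^\infty(\R^3;\R),\qquad U_0(x)\ge c_0|x|^\beta-C_0,
\]
with $c_0,\beta>0$ and $\kappa_l\in\R$. The sum over the nuclei $y_l$ is finite and may be empty.
\item[\textbf{(H2)}] \textbf{Parameter space:} The pair $p=(W,\cA)$ belongs to
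\[
 \cP:=\{W\in C^\infty(\R^3):W\ge0\}\times\mathcal S_\df(\R^3).
\]
The first factor has the topology of locally uniform convergence of all derivatives, and the second has the Schwartz topology.
\end{itemize}
\end{assumption}

The space $\cP$ is completely metrizable. So is its closed subset
\[
 \cP_{R_0}:=\{(W,0)\in\cP:\ W=0\text{ on }\BB_{R_0}\},\qquad R_0\ge0 .
\]
Let $Y$ be the form domain, with $\|\psi\|_Y^2=\|\psi\|_{H^1}^2+\int(U_0+C_0+W)|\psi|^2$. A \emph{finite energy solution} is a distributional solution of \eqref{eq:S}--\eqref{eq:M} with
\[
 (\psi,A,\pt_tA)\in L^\infty(\R;Y\times\dot H^1_\df\times L^2_\df).
\]
One exists for all initial data in this space, see Proposition~\ref{prop:exist}. Our results apply to every such solution, so uniqueness is not needed.

\begin{theorem}[Rigidity of radiationless solutions]\label{thm:rigid}
Assume \emph{(H1)--(H2)}. There is a dense $G_\delta$ set $\cG_1\subset\cP$ such that for $p\in\cG_1$, every radiationless finite energy solution is a stationary orbit. Moreover, $\cG_1\cap\cP_{R_0}$ is dense in $\cP_{R_0}$ for every $R_0$.
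\end{theorem}

\begin{theorem}[Global attraction to stationary orbits]\label{thm:main}
Assume \emph{(H1)--(H2)}.
\begin{enumerate}
\item There is a dense $G_\delta$ set $\cG\subset\cP$ with the following property. For $p\in\cG$ and every finite energy solution, there are stationary orbits $(e^{-i\mu_\pm t}\phi_\pm,A_\pm)$ with $\|\phi_\pm\|_2=\|\psi(0)\|_2$, and a real function $\gamma$, such that as $t\to\pm\infty$,
\begin{equation}\label{eq:main}
 \sup_{|t'|\le T}\big\|\psi(t+t')-e^{i\gamma(t)-i\mu_\pm t'}\phi_\pm\big\|_{H^r(\R^3)}
 +\|A(t)-A_\pm\|_{H^r(\BB_R)}\longrightarrow0
\end{equation}
for all $r<1$ and $T,R>0$. In addition, $\pt_tA(t)\rightharpoonup0$ in $L^2$.
\item For $p\in\cG_1$, and in particular for generic $p\in\cP_{R_0}$, every finite energy solution converges in $H^r\times H^r_\loc$, $r<1$, to the set of stationary orbits with the same charge.
\end{enumerate}
\end{theorem}

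Part (2) needs no external magnetic field, and $V$ may equal the Coulomb potential of an atom or molecule on an arbitrarily large ball.

\begin{remark}
Theorem~\ref{thm:rigid} does not hold for all traps. If $V$ is radial and $\cA=0$, every radial solution of the Schr\"odinger--Poisson equation solves \eqref{eq:S}--\eqref{eq:M} with $A=0$, and is radiationless.
\end{remark}

\begin{remark}
We specify how Theorem~\ref{thm:main} differs from the strongest reading of \eqref{eq:conj}. Komech conjectures convergence in $H^1_\loc$, and he interprets ``generic'' as ``open and dense''. We obtain $H^r$ for all $r<1$, a residual set of potentials, and a phase which may drift slowly. The proof gives no explicit element of $\cG$ and no upper bound on the growth of $W$. Potentials which permit ionization are not treated. Finally, the limits need not be ground states, since excited stationary orbits are themselves solutions.
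\end{remark}

\subsection{Further background}

\subsubsection{The Maxwell--Schr\"odinger system}
Without external potentials, global finite energy solutions were constructed in \cite{GNS}. Global well-posedness was proved in \cite{NW} for smoother data, and in \cite{BT} in the energy space. Modified wave operators are constructed in \cite{GV}, and stationary orbits in a Coulomb potential in \cite{CG}. We know of no published theorem on global attraction to nonzero stationary orbits for \eqref{eq:S}--\eqref{eq:M}.

\subsubsection{Global attraction in Hamiltonian systems}
The closest large data results concern fields whose nonlinear interaction passes through finitely many degrees of freedom. For a confined classical particle coupled to a scalar or Maxwell field, relaxation was proved in \cite{KSK,KS} under a Wiener condition on the form factor. For the Klein--Gordon equation with a point or rank one nonlinearity, attraction to the set of stationary orbits was proved in \cite{KK1,KK2}. The method of $\omega$-limit trajectories which we use is taken from \cite{KK1,KK2}, and \cite{KK2} has the same loss of regularity as \eqref{eq:main}. Tao \cite{Tao} constructed a compact attractor for high-dimensional nonlinear Schr\"odinger equations, without identifying its elements.

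\subsubsection{Fermi Golden Rule and resonance cascades}
The nonlinear Fermi Golden Rule goes back to \cite{Sigal,SW1}. It leads to the selection of a bound state for small solutions with finitely many modes \cite{SW2,CuM}. The cascade of \cite{CM}, extended to mixed states in \cite{CM2}, allows infinitely many modes. It requires a regularized interaction and a coupling constant which tends to zero. The relaxation mechanism of \cite{CM} resembles ours.

\subsubsection{Origin of the tools}
It is well known in inverse scattering that the shape of a source can force it to radiate \cite{BPS,Bl}. The disappearance of obstacles of small capacity is studied in \cite{RT}. Baire arguments which modify a potential near infinity are familiar from spectral theory \cite{Simon}, and our transversality argument follows the pattern of \cite{Uh,ST}. The strategy of gaining regularity before applying unique continuation comes from control theory \cite{DLZ}. We implement it with frequency dependent time intervals, as in \cite{BGT,KT}, and with estimates in $L^4_xL^2_t$, as in \cite{RV}. Our gauge is built from the conic solution operator of Oh and Tataru \cite{OT}, see also \cite{MT}.

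\subsection{Organization of the paper}

Section~\ref{sec:basic} treats compactness, radiation and static fields. Section~\ref{sec:attr} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:rigid}, which is proved in Section~\ref{sec:conv}. That proof relies on the unique continuation theorem of Section~\ref{sec:ucp}, and the required regularity is established in Section~\ref{sec:reg}. Appendix~\ref{app:A} contains the linear estimates, and Appendix~\ref{app:B} the existence of solutions.

\section{Analysis of the Maxwell--Schr\"odinger equations}\label{sec:basic}

\subsection{Conservation laws and compactness}

For a finite energy solution, $\pt_t\psi\in L^\infty_tY^*$. Hence $\psi\in C(\R;L^2)$, and the charge is conserved. We always use the representatives of $\psi$, $A$ and $F$ which are weakly continuous in time. For $u=(\psi,A)$, let
\[
 N(u):=\sup_t\Big(\|\psi\|_{H^1}+\big\||x|^{\beta/2}\psi\big\|_2+\|\nabla A\|_2+\|\pt_tA\|_2\Big).
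\]
By the diamagnetic and Hardy inequalities, the Coulomb terms in $\cE$ are bounded by $\frac12\|D\psi\|_2^2+Cm$. Moreover, $\|\psi\|_6\les\|D\psi\|_2$ and $\|A\psi\|_2\le\|A\|_6\|\psi\|_3$. Therefore
\begin{equation}\label{eq:apriori}
 m\le M,\quad\sup_t\cE\le M\quad\Longrightarrow\quad
 N(u)+\sup_t\int W\rho\,dx\le C(M,\|\cA\|_\infty),
\end{equation}
with a constant independent of $W\ge0$.

We also need solutions which are confined by hard walls. Let $O\subset\R^3$ be open. We call $u$ a \emph{solution in $O$} if $N(u)<\infty$, $\psi=0$ almost everywhere outside $O$, equation \eqref{eq:M} holds on $\R\times\R^3$, and \eqref{eq:S} holds on $\R\times O$.

\begin{lemma}[Compactness]\label{lem:comp}
Let $O,O'$ be disjoint open sets whose union has full measure. Let $u_n$ be solutions in open sets $O_n$, with potentials $(W_n,\cA_n)\in\cP$ and $\sup_nN(u_n)<\infty$. Assume that
\begin{enumerate}
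\item each compact subset of $O$ lies in $O_n$ for large $n$;
\item $\cA_n\to\cA$, and $W_n\to W$ locally uniformly on $O$, where $(W,\cA)\in\cP$;
\item $\psi_n\to0$ in $L^\infty_tL^2(K)$ for each compact $K\subset O'$.
\end{enumerate}
Then a subsequence converges to a solution $u$ in $O$ with potentials $(W,\cA)$, in the sense that
\begin{equation}\label{eq:conv}
 (\psi_n,A_n)\to(\psi,A)\ \text{ in }C_\loc(\R;H^r\times H^r_\loc),\qquad
 F_n(t)\rightharpoonup F(t)\ \text{ in }L^2
\end{equation}
for all $r<1$ and all $t$. We have $N(u)\le\sup_nN(u_n)$. If $O=\R^3$, then $\cE(t)\le\liminf_n\cE_n(t)$.
\end{lemma}

\begin{proof}
On compact subsets of $O$, $\pt_t\psi_n$ is bounded in $L^\infty_tH^{-1}$. The theorems of Rellich and Arzel\`a--Ascoli give convergence in $C_\loc(\R;L^2)$ on these sets. On compact subsets of $O'$ we use (3). Sets of small measure are controlled by the $L^6$ bound, and large $|x|$ by the weight in $N$. Thus $\psi_n\to\psi$ in $C_\loc(\R;L^2(\R^3))$, and we interpolate with the $H^1$ bound. The other assertions in \eqref{eq:conv} follow because $\pt_tA_n$ is bounded in $L^\infty_tL^2$, and $\pt_tF_n$ in $L^\infty_tH^{-1}$.

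Each nonlinear term contains at most one factor $\nabla\psi_n$, while $\psi_n$ and $A_n$ converge strongly in $L^q_\loc$ for $q<6$. Also, $\Phi_n(t)\to\Phi(t)$ uniformly. Hence the equations pass to the limit. The Coulomb terms of the energy converge, and the remaining terms are lower semicontinuous by weak convergence and Fatou's lemma.
\end{proof}

\subsection{Radiation and the Fermi Golden Rule}

\begin{lemma}\label{lem:rad}
Let $u$ be a solution in an open set. Then the limits \eqref{eq:Omega} exist, and the following hold.
\begin{enumerate}
\item For each test wave $Z$, the numbers $\Omega^\pm(Z)$ pass to the limit in Lemma~\ref{lem:comp}.
\item If $|t_n|\to\infty$ and $u(\cdot+t_n)$ converges as in \eqref{eq:conv}, the limit is radiationless.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{eq:M}, $\pt_tB=-\curl E$ and $\dv B=0$, we get
\begin{equation}\label{eq:flux}
 \pt_t\Omega(t,Z)=\int j\cdot\curl Z\,dx .
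\end{equation}
By Kirchhoff's formula, $Z(t)$ is supported in $\big||x|-|t|\big|\le C_Z$, and $|\nabla Z|\le C_Z\langle t\rangle^{-1}$. For every measurable set $S$, $\|j\|_{L^1(S)}\le2\|D\psi\|_2\|\psi\|_{L^2(S)}$. So \eqref{eq:flux} is $O(\langle t\rangle^{-1-\beta/2})$, with a constant depending only on $Z$, $N(u)$ and $\|\cA\|_\infty$. The limits therefore exist and are attained at a uniform rate, which proves (1).

We have $|\Omega^\pm(Z)|\les\|F\|_{L^\infty_tL^2}\|\nabla_{t,x}Z(0)\|_2$. Thus $\Omega^\pm$ extend to bounded functionals on the Hilbert space of free waves of finite energy. The functionals of $u(\cdot+t_n)$ are $Z\mapsto\Omega^\pm(Z(\cdot-t_n))$. By the Riemann--Lebesgue lemma, $Z(\cdot-t_n)\rightharpoonup0$ in this Hilbert space. Now (2) follows from (1).
\end{proof}

By \eqref{eq:flux}, $\Omega^+-\Omega^-$ describes the space-time Fourier transform of $\curl j$ on the light cone. For a beat between two modes, this is the restriction to the resonance sphere which enters the Fermi Golden Rule.

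\subsection{Static fields and stationary orbits}

Let $H_*=-(\nabla-iA_*-i\cA)^2+V+\Phi_*$, where $A_*\in\dot H^1_\df$ and $\Phi_*\in L^\infty$. Let $\Sigma$ be open and connected. We use two elliptic facts.
\begin{itemize}
\item[(E1)] If $g\in H^1_\loc(\Sigma)$ and $H_*g\in L^2_\loc$, then $g\in H^2_\loc\subset C^0$. Indeed, $\Delta g\in L^{3/2}_\loc$ gives $\nabla g\in L^3_\loc$, and then $\Delta g\in L^2_\loc$.
\item[(E2)] If moreover $H_*g=\mu g$ and $g$ vanishes on a ball, then $g=0$ on $\Sigma$. This follows from Wolff's theorem \cite{W}, which gives this conclusion for $H^2_\loc$ solutions of $|\Delta g|\le q_0|g|+q_1|\nabla g|$ with $q_0\in L^{3/2}_\loc$ and $q_1\in L^3_\loc$.
\end{itemize}

\begin{lemma}[Static fields]\label{lem:static}
Let $u$ be a solution in $O$. Let $\Sigma\subset O$ be open and connected, with $\pt_tF=0$ on $\R\times\Sigma$. Then there are $\mu\in\R$ and real functions $\theta(t,x)$, $\Phi_*(x)$ such that
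\begin{equation}\label{eq:static}
 \psi=e^{i\theta-i\mu t}\psi(0),\qquad A=A(0)+\nabla\theta,\qquad\Phi=\Phi_*-\pt_t\theta
 \qquad\text{on }\R\times\Sigma .
\end{equation}
If $\Sigma=\R^3$, then $\theta=0$. If $\Sigma$ contains no nucleus, then $\psi$, $A$ and all their spatial derivatives are bounded on $\R\times K$ for each compact $K\subset\Sigma$.
\end{lemma}

\begin{proof}
On $\Sigma$, both $\rho=\dv E$ and $j=\curl B$ are static. Let $\Phi_*$ be a weak-$*$ limit point in $L^\infty$ of $T^{-1}\int_0^T\Phi\,dt$ as $T\to\infty$. Since $A$ is bounded in $L^6$, averaging gives $E=-\nabla\Phi_*$ on $\Sigma$. Put $\theta=\int_0^t(\Phi_*-\Phi)\,dt'$ and $A_*=A(0)$. The last two identities in \eqref{eq:static} follow. The function $\theta$ is harmonic on $\Sigma$, and $\nabla\theta$ is bounded in $L^6(\Sigma)$. So its spatial derivatives of positive order are locally bounded, uniformly in $t$. If $\Sigma=\R^3$, then $\Phi$ is static and $\theta=0$.

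The function $g=e^{-i\theta}\psi\in L^\infty_tH^1_\loc(\Sigma)$ solves $i\pt_tg=H_*g$. Both $|g|^2=\rho$ and
\[
 \bar g\nabla g=\tfrac12\nabla\rho+\tfrac i2j+i\rho(A_*+\cA)
\]
are static. We multiply the identity $\bar g\nabla g(t)=\bar g\nabla g(t')$ by $g(t)g(t')$ and cancel $\rho$. This gives
\begin{equation}\label{eq:wronski}
 g(t')\nabla g(t)=g(t)\nabla g(t'),
\end{equation}
which also holds where $\rho=0$.

For $\alpha\in C_c^\infty(\R)$, the function $g_\alpha=\int\alpha(t)g(t)\,dt$ is continuous by (E1). Call a ball $Q\Subset\Sigma$ \emph{good} if some $g_\alpha$ has no zero on $\overline Q$. Integrating \eqref{eq:wronski} against $\alpha(t')$ gives $\nabla(g(t)/g_\alpha)=0$ on such a ball. Thus $g(t)=c(t)g_\alpha$ there, with $|c|$ a nonzero constant. The Schr\"odinger equation then forces $g(t)=e^{-i\mu_Qt}g(0)$ on $Q$, for some $\mu_Q\in\R$.

A weak limit point $g_Q$ of $T^{-1}\int_0^Te^{i\mu_Qt}g\,dt$ solves $H_*g_Q=\mu_Qg_Q$ on $\Sigma$. It is nonzero on $Q$, and it vanishes on any good ball $Q'$ with $\mu_{Q'}\ne\mu_Q$. By (E2), all good balls have the same frequency $\mu$. Outside their union every $g_\alpha$ vanishes, so $g=0$ almost everywhere there. This proves \eqref{eq:static}.

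Finally, $\phi=\psi(0)$ satisfies $H_*\phi=\mu\phi$, $-\Delta A_*=j$ and $-\Delta\Phi_*=\rho$ on $\Sigma$. By (E1), $j,\rho\in L^6_\loc$, so $A_*,\Phi_*\in C^{1,1/2}_\loc$. Away from the nuclei, Schauder estimates show that $\phi$, $A_*$ and $\Phi_*$ are smooth.
\end{proof}

\section{Stationary orbits and proof of global attraction}\label{sec:attr}

A stationary orbit with $m>0$ is determined, up to its phase, by the class $[\phi]$ in the metric space $L^2/U(1)$. Indeed, $A_*$ is the unique minimizer of the strictly convex functional $A\mapsto\|D\phi\|_2^2+\frac12\|\nabla A\|_2^2$ on $\dot H^1_\df$, and
\begin{equation}\label{eq:mu}
 \mu\,m=\|D\phi\|_2^2+\int(V+\Phi)\rho\,dx .
\end{equation}
A \emph{stationary continuum} is a nonempty compact connected set of such classes, with a common charge and bounded energies.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:rigid}]
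Let $p\in\cG_1$ and $t_n\to+\infty$. By Lemma~\ref{lem:comp}, a subsequence of $u(\cdot+t_n)$ converges to a finite energy solution. The limit has the same charge $m$, and its energy is at most $\sup_t\cE$. It is radiationless by Lemma~\ref{lem:rad}, and hence a stationary orbit by Theorem~\ref{thm:rigid}. The same holds for $t_n\to-\infty$. This proves (2).

Let $\cG=\cG_1\cap\cG_2$, with $\cG_2$ from Proposition~\ref{prop:cont} below, and let $p\in\cG$. If $m=0$, the only stationary orbit is zero. Otherwise, $t\mapsto[\psi(t)]$ is a continuous curve with relatively compact range. Its $\omega$-limit set is therefore a stationary continuum, and so it is a single point $[\phi_+]$. For $t>0$, choose $\gamma(t)$ to minimize $\|\psi(t)-e^{i\gamma}\phi_+\|_2$. Then every limit of $(e^{-i\gamma(t_n)}\psi(\cdot+t_n),A(\cdot+t_n))$ in the sense of \eqref{eq:conv} equals $(e^{-i\mu_+t}\phi_+,A_+)$. This proves (1) for $t\to+\infty$, and the case $t\to-\infty$ is identical.
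\end{proof}

\begin{proposition}[Absence of continua]\label{prop:cont}
There is a dense $G_\delta$ set $\cG_2\subset\cP$ such that for $p\in\cG_2$, every stationary continuum is a point.
\end{proposition}

\begin{proof}
For $M\in\mathbb N$, let $\mathcal Z_M$ be the set of those $p$ which admit a stationary continuum with charge in $[1/M,M]$, energies at most $M$, and diameter at least $1/M$. By Baire's theorem, it suffices to show that $\mathcal Z_M$ is closed and has empty interior.

\smallskip\noindent\emph{Step 1: Closedness.}
Let $p_n\in\mathcal Z_M$ and $p_n\to p$. By \eqref{eq:apriori}, the corresponding continua lie in a fixed compact subset of $L^2/U(1)$. A subsequence converges in the Hausdorff distance to a compact connected set with constant charge and diameter at least $1/M$. The frequencies are bounded by \eqref{eq:mu}. Lemma~\ref{lem:comp} shows that the points of the limit are stationary for $p$, with energy at most $M$. Hence $p\in\mathcal Z_M$.

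\smallskip\noindent\emph{Step 2: Fredholm structure.}
Fix $p\in\cP$. Consider $p+\sum_{i=1}^nw_ip_i$ with $w\in\R^n$, where $p_i=(W_i,\cA_i)\in\cP$ have compact supports. The space $Y$ does not depend on $w$. On the real Hilbert space $\cX=Y\times\dot H^1_\df$, put
\[
 \cE_w(u)=\|D\phi\|_2^2+\int\big(V+\tfrac12\Phi\big)\rho\,dx+\tfrac12\|\nabla A\|_2^2,\qquad
 \cF(w,\mu,u)=d_u(\cE_w-\mu m)\in\cX^*,
\]
where $u=(\phi,A)$. The map $\cF$ is a continuous polynomial, and its zeros are the stationary orbits.

It is the sum of a fixed isomorphism $\cX\to\cX^*$ and a compact map. Indeed, the lower order terms in the first component are bounded in $L^{3/2}+L^2$ on bounded sets, and this space embeds compactly into $Y^*$. The lower order term in the second component is $-j$. It is bounded in $L^{3/2}$, and $\|j\|_{L^{6/5}(|x|>R)}\le2\|\phi\|_{L^3(|x|>R)}\|D\phi\|_2$ is uniformly small for large $R$. So it ranges in a compact subset of $\dot H^{-1}$. It follows that bounded sets of zeros are relatively compact, and that the Hessian $\cH=\pt_u\cF$ is a symmetric Fredholm operator of index zero.

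\smallskip\noindent\emph{Step 3: Transversality.}
Let $(0,\mu,u)$ be a zero with $\phi\neq0$. Suppose that $X=(\xi,a)\in\ker\cH$ annihilates $\pt_{w_i}\cF$ for every possible choice of $p_i$. We claim that $X\in\R(i\phi,0)$.

Let $\delta\rho$ and $\delta j$ be the derivatives of $\rho$ and $j$ along $X$. Since $\pt_{w_i}\cE_w=\int(W_i\rho-\cA_i\cdot j)$, we have $\delta\rho=0$, and $\delta j$ annihilates all divergence free test fields. The second component of $\cH X=0$ now gives $a=0$. The first component then reads $(-D^2+V+\Phi-\mu)\xi=0$. Thus every $\phi+s\xi$ is an eigenfunction of the same operator and has a divergence free current. So $\delta j\in L^1$ is both divergence free and curl free, and $\delta j=0$.

By (E1), there is a ball on which $|\phi|$ is bounded below. There $\delta\rho=0$ means $\xi=i\vartheta\phi$ with $\vartheta$ real, and $\delta j=2\rho\nabla\vartheta$. Hence $\vartheta$ is constant, and (E2) proves the claim.

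By phase invariance, $\langle\cF,(i\phi,0)\rangle=0$ identically. Therefore, for a suitable finite family $(p_i)$,
\begin{equation}\label{eq:onto}
 \operatorname{Ran}(\pt_w\cF,\cH)=\{f\in\cX^*:\langle f,(i\phi,0)\rangle=0\}
\end{equation}
at the given zero. This is an open condition on the zero set. The zeros with $w=0$, $1/(2M)\le m\le2M$ and $\cE_0\le2M$ form a compact set, so one family serves for all of them. By compactness again, there is $\delta>0$ such that \eqref{eq:onto} holds on
\[
 \cN=\big\{(w,\mu,u):\ \cF=0,\ |w|<\delta,\ 1/(2M)<m<2M,\ \cE_w<2M\big\}\big/U(1).
\]
Near a point with profile $\phi_0$, restrict both $u$ and the functional $\cF$ to the hyperplane $\im\langle\phi_0,\phi\rangle=0$. The restricted map has the same zeros modulo phase. By \eqref{eq:onto}, it is a Fredholm submersion of index $n+1$. Hence $\cN$ is a real analytic manifold of dimension $n+1$.

\smallskip\noindent\emph{Step 4: Conclusion.}
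By Sard's theorem, the projection $\cN\to\R^n$ has arbitrarily small regular values $w$ with all $w_i>0$. The fiber $\cN_w$ is an analytic manifold of dimension one. Suppose that $p+\sum w_ip_i\in\mathcal Z_M$. The corresponding continuum is compact and connected in $\cN_w$ as well, because the two topologies agree on compact sets of zeros. So it contains an arc.

Let $\mathcal C$ be the component of $\cN_w$ which contains this arc. By analyticity, $m$ is constant on $\mathcal C$. Since $d\cE_w=\mu\,dm$ along $\mathcal C$, the energy is constant too. Thus $\mathcal C$ is compact, and $\mu$ has a critical point on it. At that point, a nonzero tangent vector gives $X\notin\R(i\phi,0)$ with $\cH X=0$ and $dm(X)=0$. As $w$ is a regular value, for each $i$ there are $\mu_i\in\R$ and $X_i\in\cX$ with
\[
 \pt_{w_i}\cF-\mu_i\,dm+\cH X_i=0 .
\]
Pairing with $X$ gives $\langle\pt_{w_i}\cF,X\rangle=0$. So $X$ annihilates the range in \eqref{eq:onto}, which is a contradiction. Hence $p$ is not an interior point of $\mathcal Z_M$.
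\end{proof}

\section{Convergence analysis: limits of perforated traps}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Fix $M\in\mathbb N$ and $g\in C_c^\infty(\R\times\R^3;\R^6)$. Let $\mathcal Y_{M,g}$ be the set of those $p\in\cP$ which admit a radiationless finite energy solution with
\begin{equation}\label{eq:bad}
 m\le M,\qquad\sup_t\cE\le M,\qquad|\langle\pt_tF,g\rangle|\ge1/M .
\end{equation}
By \eqref{eq:apriori} and Lemmas~\ref{lem:comp} and~\ref{lem:rad}, this set is closed. We prove the following.

\smallskip\noindent\textbf{Claim.}
\emph{Let $(W,\cA)\in\cP$, and let $R>1$ be such that $\BB_R$ contains the nuclei. Then there is $(W',\cA)\in\cP\setminus\mathcal Y_{M,g}$ with $W'=W$ on $\BB_{R-1}$.}

\smallskip
The claim implies the theorem. Indeed, $W'\to W$ as $R\to\infty$. So the complement of $\mathcal Y_{M,g}$ is dense in $\cP$, and its trace on $\cP_{R_0}$ is dense there. Let $\cG_1$ be the intersection of these complements, over all $M$ and a countable dense set of $g$. Baire's theorem gives the asserted density. For $p\in\cG_1$, every radiationless finite energy solution satisfies $\pt_tF=0$. It is then a stationary orbit by Lemma~\ref{lem:static}.

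Suppose that the claim is false. Choose a dense sequence $(\omega_l)$ in $S^2$. For $n\in\mathbb N$ and $0<\epsilon<1$, define
\begin{gather*}
 L_n=\{r\omega_l:\ r\ge R,\ l\le n\},\qquad
 O_{n,\epsilon}=\{x\in\BB_{5R}:\dist(x,L_n)>\epsilon\},\\
 O'_{n,\epsilon}=\{|x|>5R\}\cup\{\dist(x,L_n)<\epsilon\}.
\end{gather*}
The set $O'_{n,\epsilon}$ is open and connected. Let $G_{n,\epsilon}\ge0$ be a smooth function which is positive exactly on this set. For every $\Lambda\in\mathbb N$, the potentials $(W+\Lambda G_{n,\epsilon},\cA)$ admit a radiationless solution $u_{n,\epsilon,\Lambda}$ which satisfies \eqref{eq:bad}. By \eqref{eq:apriori}, $N(u_{n,\epsilon,\Lambda})$ is bounded uniformly in all three parameters.

We take three successive limits along subsequences, using Lemma~\ref{lem:comp}. Each limit has potentials $(W,\cA)$ and obeys the same bound on $N$. It is radiationless by Lemma~\ref{lem:rad}, and it satisfies $|\langle\pt_tF,g\rangle|\ge1/M$.

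\smallskip\noindent\emph{Step 1: $\Lambda\to\infty$.}
By \eqref{eq:apriori}, $\sup_t\int G_{n,\epsilon}|\psi_{n,\epsilon,\Lambda}|^2\le C/\Lambda$. So the limit $u_{n,\epsilon}$ is a solution in $O_{n,\epsilon}$. Lemma~\ref{lem:ext} below shows that its field is static on $O'_{n,\epsilon}$. For $\alpha\in C_c^\infty(\R)$ and $\eta\in C_c^\infty((R,\infty))$, we associate to a solution the function
\begin{equation}\label{eq:trace}
 e_{\alpha,\eta}(\omega)=\iint\alpha'(t)\eta(r)E(t,r\omega)\,dr\,dt,\qquad\omega\in S^2 .
\end{equation}
For $u_{n,\epsilon}$, it vanishes near $\omega_1,\dots,\omega_n$. By Lemma~\ref{lem:trace} below, these functions are uniformly bounded in $C^{1/3}(S^2)$. In the next two limits they converge weakly, and hence uniformly.

\smallskip\noindent\emph{Step 2: $\epsilon\to0$.}
The limit $u_n$ is a solution in $\BB_{5R}\setminus L_n$, and $e_{\alpha,\eta}(\omega_l)=0$ for $l\le n$. A segment has zero capacity in $\R^3$. More precisely, logarithmic cutoffs give Lipschitz functions $\zeta_\delta(x)$ which vanish near $L_n$ and tend to $1$ in $H^1(\BB_{5R})$. The right side of \eqref{eq:S} belongs to $L^\infty_tH^{-1}(\BB_{5R})$. We test \eqref{eq:S} with $\zeta_\delta f$, where $f\in C_c^\infty(\R\times\BB_{5R})$, and let $\delta\to0$. This shows that $u_n$ is a solution in $\BB_{5R}$.

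\smallskip\noindent\emph{Step 3: $n\to\infty$.}
The limit $u$ is a solution in $\BB_{5R}$. For it, $e_{\alpha,\eta}$ is continuous and vanishes at every $\omega_l$, so it vanishes identically. Since $\alpha$ and $\eta$ are arbitrary, $\pt_tE=0$ for $|x|>R$. In that region $\pt_t^2B=0$, and boundedness in $L^2$ gives $\pt_tB=0$. Theorem~\ref{thm:ucp} now yields $\pt_tF=0$ everywhere. This contradicts $|\langle\pt_tF,g\rangle|\ge1/M$.
\end{proof}

It remains to prove the two lemmas on the field which were used above.

\begin{lemma}[The field outside a nonradiating source]\label{lem:ext}
Let $u$ be a radiationless solution in an open set. Suppose that $\psi=0$ on $\R\times O'$, where $O'$ is open and connected and has bounded complement. Then $\pt_tF=0$ on $\R\times O'$.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:flux} from $t_0$ to $\pm\infty$, for test waves with $Z(t_0)=0$. Since $\Omega^\pm=0$, the result says that $B$ is both the retarded and the advanced potential of $S=\curl j$:
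\[
 B(t,x)=\int\frac{S(t\mp|x-y|,y)}{4\pi|x-y|}\,dy .
\]
To study large $|x|$, we may mollify these identities in $(t,x)$. Then $S$ is smooth and bounded, and it is supported in $|y|\le r_0$ for some fixed $r_0$.

Fix $r=|x|>r_0$. Take the distributional Fourier transform in time, with dual variable $\nu$, and project on a spherical harmonic $Y_{lk}$. The addition theorem for $e^{\pm i\nu|x-y|}/(4\pi|x-y|)$ gives, on $\nu>0$,
\[
 \widehat B_{lk}(\nu,r)=\pm i\nu\,h_l^\pm(\nu r)\,S_{lk}(\nu).
\]
Here $h_l^\pm$ are the spherical Hankel functions, and the distribution
\[
 S_{lk}(\nu)=\frac12\int(h_l^++h_l^-)(\nu|y|)\,\overline{Y_{lk}}(y/|y|)\,\widehat S(\nu,y)\,dy
\]
depends neither on $r$ nor on the sign. Subtracting, we get $(h_l^++h_l^-)(\nu r)S_{lk}(\nu)=0$ for every $r>r_0$. The first factor has isolated zeros, so $S_{lk}=0$ on $\nu>0$. Since $B$ is real, its time spectrum in $|x|>r_0$ is contained in $\{0\}$. Since it is bounded, it is static there.

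On $\R\times O'$ we have $\Box\pt_tB=0$. We use Holmgren's theorem in the following form \cite[Theorem 8.6.8]{H}. Let $X_1\subset X_2$ be open convex sets, such that every characteristic hyperplane which meets $X_2$ also meets $X_1$. Then a distributional solution of a constant coefficient equation in $X_2$ which vanishes on $X_1$ is zero. This applies to $X_i=\R\times Q_i$ for any balls $Q_1\subset Q_2\subset O'$. A chain of balls gives $\pt_tB=0$ on $\R\times O'$. There, $\pt_tE=\curl B$ is static, and it vanishes because $E$ is bounded in $L^2$.
\end{proof}

\begin{lemma}[Traces of the electric field on rays]\label{lem:trace}
For a solution in any open set, the function \eqref{eq:trace} satisfies $\|e_{\alpha,\eta}\|_{C^{1/3}(S^2)}\le C(\alpha,\eta,N(u),\|\cA\|_\infty)$.
\end{lemma}

\begin{proof}
Write $f_\alpha=\int\alpha(t)f(t)\,dt$. Since $j\in L^\infty_tL^{3/2}$, we have $\curl B_\alpha=j_\alpha-E_{\alpha'}\in L^{3/2}_\loc$ and $\dv B_\alpha=0$. Hence $B_\alpha\in W^{1,3/2}_\loc\subset L^3_\loc$ for every $\alpha$. Next, $\curl E_\alpha=B_{\alpha'}\in L^3_\loc$ and $\dv E_\alpha=\rho_\alpha\in L^3$. Hence $E_\alpha\in W^{1,3}_\loc$ for every $\alpha$. It follows that $e_{\alpha,\eta}\in W^{1,3}(S^2)\subset C^{1/3}(S^2)$. All bounds depend only on the stated quantities.
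\end{proof}

\section{Unique continuation from a shell}\label{sec:ucp}

In this section and the next, $R>1$, the nuclei lie in $\BB_R$, and $\Sigma=\{R<|x|<5R\}$.

\begin{theorem}\label{thm:ucp}
Let $u$ be a solution in $\BB_{5R}$ with $\pt_tF=0$ for $|x|>R$. Then $\pt_tF=0$ on $\R\times\R^3$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:reg} and Sobolev embedding give, for some $q>3$,
\begin{equation}\label{eq:regbd}
 \psi,A\in L^\infty(\R\times\BB_{4R}),\qquad\nabla\psi,\nabla A\in L^\infty_tL^q(\BB_{4R}).
\end{equation}
Fix $h\in\R$. For a function $g$, write $g^h=g(\cdot+h)$ and $\tilde g=g^h-g$. The differences $\tilde E$, $\tilde B$, $\tilde\rho$ and $\tilde j$ are supported in $\overline\BB_R$. We must show that $\tilde E=\tilde B=0$.

\smallskip\noindent\emph{Step 1: A gauge supported in a cone.}
Put
\[
 \Gamma=\{z:\ z_3\le-10|(z_1,z_2)|\},\qquad K=\overline\BB_R+\Gamma,\qquad S=K\cap\{x_3\ge-3R\}.
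\]
The set $S$ is a compact convex subset of $\BB_{4R}$, and $\BB_{4R}\setminus K$ is a connected subset of $\Sigma$. Let $k(z)=k_0(z/|z|)\,z/|z|^3$, where $k_0\in C^\infty(S^2)$ is supported in $\Gamma$ and has integral one. Then $\dv k=\delta_0$. Define
\[
 a(x)=\int\tilde B(x-z)\times k(z)\,dz,\qquad a_0(x)=-\int\tilde E(x-z)\cdot k(z)\,dz,\qquad c=k*a_0 .
\]
These functions are supported in $K$, and each integral extends over a compact set. The vector triple product, together with $\dv\tilde B=0$ and $\pt_t\tilde B=-\curl\tilde E$, gives
\begin{equation}\label{eq:pot}
 \curl a=\tilde B,\qquad-\pt_ta-\nabla a_0=\tilde E,\qquad\dv c=a_0 .
\end{equation}
The Calder\'on--Zygmund theorem gives $a,a_0,c\in L^\infty_tH^1_\loc$, and then $\pt_ta\in L^\infty_tL^2_\loc$. Since $\tilde B\in L^\infty_tL^q$, $a$ is bounded on $\R\times\BB_{4R}$. From $\Box\tilde B=\curl\tilde j$ and $\dv\tilde E=\tilde\rho$, we obtain
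\begin{equation}\label{eq:ac}
 \Box a=\int(\curl\tilde j)(x-z)\times k(z)\,dz,\qquad
 \Delta c=-k*\tilde\rho-k*\dv\pt_ta .
\end{equation}

By \eqref{eq:pot}, the potentials $(\Phi+a_0,A+a)$ and $(\Phi^h,A^h)$ have the same field. So there is a real function $\vartheta$, unique up to a constant, with
\[
 \nabla\vartheta=A+a-A^h,\qquad\pt_t\vartheta=\Phi^h-\Phi-a_0 .
\]
On $\R\times\BB_{4R}$, the function $\psi'=e^{i\vartheta}\psi^h$ solves \eqref{eq:S} with the potentials $(\Phi+a_0,A+a)$. It obeys the same bounds \eqref{eq:regbd} as $\psi$.

On the connected set $\R\times(\BB_{4R}\setminus K)$, both $a$ and $a_0$ vanish, and \eqref{eq:static} holds. Therefore $\vartheta-\theta+\theta^h$ is constant on this set. We normalize $\vartheta$ so that the constant is $\mu h$. Then $f:=\psi'-\psi$ vanishes on this set. Subtracting the two Schr\"odinger equations gives
\[
 (i\pt_t+D^2-V-\Phi)f=\big(2ia\cdot D+i\dv a+|a|^2+a_0\big)\psi' .
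\]
Put $\cL=i\pt_t+\Delta$. Using \eqref{eq:regbd} and the gauge invariance of $\rho$ and $j$, we find on $\R\times\BB_{4R}$ that
\begin{equation}\label{eq:point}
 |\cL f|+|\tilde\rho|+|\tilde j|\les|\nabla f|+|\nabla a|+|\nabla c|+Q\,(|f|+|a|),
\end{equation}
where $Q=1+|\nabla\psi|+|\nabla\psi'|+\sum_l|x-y_l|^{-1}$.

\smallskip\noindent\emph{Step 2: Weighted estimates.}
Let
\begin{equation}\label{eq:weight}
 \varphi(x)=\tfrac12|x|^2+10Rx_3+12R^2 .
\end{equation}
Then $\varphi\ge2R^2$ on $\BB_R$, and $\varphi\le0$ on $S\cap\{x_3\le-2R\}$. For large $\tau$, put
\[
 \|g\|_\tau=\Big\|\frac{e^{\tau\varphi}g}{\cosh t}\Big\|_{L^2(\R\times S)},\qquad
 \|g\|_{1,\tau}=\|\nabla g\|_\tau+\tau\|g\|_\tau,
\]
and
\[
 X_\tau=\|f\|_{1,\tau}+\|a\|_{1,\tau}+\|\pt_ta\|_\tau+\|c\|_{1,\tau}<\infty .
\]
The constants below may depend on $u$, $h$ and $R$, but not on $\tau$. Let $\zeta(x_3)$ be smooth, equal to $1$ for $x_3\ge-2R$, and equal to $0$ for $x_3\le-5R/2$. Then $\zeta f$, $\zeta a$ and $\zeta c$ are supported in $\R\times S$. On the part of $S$ where $\zeta\ne1$, we have $e^{\tau\varphi}\le1$.

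Apply the Sobolev and Hardy inequalities to $\zeta e^{\tau\varphi}f$ and $\zeta e^{\tau\varphi}a$ at each time. Since $\nabla\psi,\nabla\psi'\in L^\infty_tL^3$, this gives $\|Qf\|_\tau+\|Qa\|_\tau\les X_\tau+1$. By Lemma~\ref{lem:cone}, convolution with $k$ and with $\nabla k$ is bounded for $\|\cdot\|_\tau$, uniformly in $\tau$. Hence \eqref{eq:ac} and \eqref{eq:point} imply
\[
 \|\cL f\|_\tau+\|\Box a\|_\tau+\|\Delta c\|_\tau\les X_\tau+1 .
\]

Now apply Lemma~\ref{lem:carl} to $\zeta f/\cosh t$, $\zeta a/\cosh t$ and $\zeta c/\cosh t$, with the operators $\cL$, $-\Box$ and $\Delta$ respectively. The commutators with $1/\cosh t$ have weighted norm $O(X_\tau)$. Those with $\zeta$ have weighted norm $O(1)$. The region $\zeta\ne1$ contributes $O(\tau)$ to $X_\tau$. Therefore
\[
 X_\tau\les\tau^{-1/2}(X_\tau+1)+\tau,
\]
and $X_\tau\les\tau$ for large $\tau$. Since $e^{\tau\varphi}\ge e^{2R^2\tau}$ on $\BB_R$, letting $\tau\to\infty$ shows that $a$ and $c$ vanish on $\R\times\BB_R$. By \eqref{eq:pot}, so do $\tilde B$ and $\tilde E$.
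\end{proof}

\section{Regularity bounds inside the shell}\label{sec:reg}

\begin{proposition}\label{prop:reg}
Under the hypotheses of Theorem~\ref{thm:ucp}, $\psi$ and $A$ belong to $L^\infty_tH^s(\BB_{4R})$ for $s=\frac32+\frac1{50}$.
\end{proposition}

By Lemma~\ref{lem:static}, $\psi$ and $A$ are smooth in $x$ on $\Sigma$, with local bounds which are uniform in time. Fix $\chi,\tilde\chi\in C_c^\infty(\BB_{5R})$ with $\chi=1$ on $\BB_{4R}$ and $\tilde\chi=1$ near $\supp\chi$. Put
\[
 v=\chi\psi,\qquad b=\tilde\chi(A+\cA),\qquad q=-\tilde\chi\sum_l\kappa_l|x-y_l|^{-1}.
\]
Then
\begin{equation}\label{eq:v}
 \cL v=2ib\cdot\nabla v+(|b|^2+q)v+g,
\end{equation}
where $g=(U_0+W+\Phi)v+2\nabla\chi\cdot D\psi+(\Delta\chi)\psi\in L^\infty_tH^1$. Moreover, $\dv b\in L^\infty_tH^n$ for every $n$. We consider the condition
\begin{equation}\label{eq:b}
 b\in L^\infty_tH^{1+\sigma},\qquad\pt_tb\in L^\infty_tH^\sigma,
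\end{equation}
which holds for $\sigma=0$. We will use the Sobolev product rule
\begin{equation}\label{eq:prod}
 H^{s_1}\cdot H^{s_2}\subset H^{s_1+s_2-3/2},\qquad s_1,s_2<\tfrac32,\quad s_1+s_2>0 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Suppose that $v\in L^\infty_tH^s$ with $1\le s\le\frac32$, and let $\sigma=\max\{s-\frac54,0\}$. If $\sigma>0$, then \eqref{eq:prod} gives $\bar\psi\nabla\psi\in H^{5/4}\cdot H^{s-1}\subset H^\sigma$ and $(A+\cA)|\psi|^2\in H^1\cdot H^1\subset H^\sigma$. These bounds hold locally in $\BB_{5R}$, uniformly in time. Thus \eqref{eq:b} holds by Lemma~\ref{lem:field}. For either value of $\sigma$, Lemma~\ref{lem:gain} gives $v\in L^\infty_tH^{s+1/50}$.

Starting at $s=1$, we reach $s=\frac32+\frac1{50}$ after $26$ steps. For this $s$, elements of $H^s$ are multipliers on $H^{s-1}$, so $j\in L^\infty_tH^{s-1}_\loc(\BB_{5R})$. Lemma~\ref{lem:field} then gives $b\in L^\infty_tH^s$.
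\end{proof}

\begin{lemma}[Regularity of the field]\label{lem:field}
If $0<\sigma\le1$ and $j\in L^\infty_tH^\sigma_\loc(\BB_{5R})$, then \eqref{eq:b} holds.
\end{lemma}

\begin{proof}
Since $B$ is smooth and static on $\Sigma$, we have $\Box(\chi B)=\chi\curl j-[\Delta,\chi]B\in L^\infty_tH^{\sigma-1}$. Write Duhamel's formula on $[t-11R,t]$. By the strong Huygens principle, the homogeneous part vanishes on $\BB_{6R}$ at time $t$. The energy estimate for the inhomogeneous part gives $\chi B\in L^\infty_tH^\sigma$ and $\chi\pt_tB\in L^\infty_tH^{\sigma-1}$. We conclude by interior regularity for $-\Delta A=\curl B$ and its time derivative.
\end{proof}

\begin{lemma}[Gain of regularity for the wave function]\label{lem:gain}
Let $1\le s\le\frac32$ and $\sigma=\max\{s-\frac54,0\}$. If $v\in L^\infty_tH^s$ and \eqref{eq:b} holds, then $v\in L^\infty_tH^{s+1/50}$.
\end{lemma}

\begin{proof}
The reason for the gain is that a wave of frequency $\lambda$ would leave $\supp\chi$ in a time of order $1/\lambda$. We express this through a virial identity on short time intervals.

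Let $P_\nu$, $\nu=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections in $x$, and let $v_\nu=P_\nu v$. Fix a large dyadic $\lambda$. Write
\[
 f^<=P_{\le\lambda/64}f,\qquad f^>=f-f^<,\qquad v_\sim=\sum_{\lambda/4\le\nu\le4\lambda}v_\nu .
\]
With suprema taken over all time intervals $J$ of length $1/\lambda$, define
\[
 [f]_p=\sup_J\Big\|\Big(\lambda\int_J|f|^2dt\Big)^{1/2}\Big\|_{L^p_x},\qquad
 \{f\}_p=\sup_J\big\|\sup_{t\in J}|f|\big\|_{L^p_x}.
\]
These norms are translation invariant, so convolution with an integrable kernel in $x$ is bounded. We have $[f_1f_2]_p\le\{f_1\}_{p_1}[f_2]_{p_2}$ for H\"older exponents, and $[f]_p\le\|f\|_{L^\infty_tL^p}$ for $p\ge2$. If $|I|\ge1/\lambda$, then $|I|^{-1}\int_I\int|f_1f_2|\les[f_1]_p[f_2]_{p'}$. All constants below are independent of $\lambda$.

\smallskip\noindent\emph{Step 1: The coefficients.}
We use $\sup_J|f|\le|f(t_0)|+\int_J|\pt_tf|\,dt$ for $t_0\in J$. Applied to $|f|^4$, it gives
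\[
 \{f\}_4^4\le\|f\|_{L^\infty_tL^4}^4+4\lambda^{-1}\|f\|^3_{L^\infty_tL^6}\|\pt_tf\|_{L^\infty_tL^2}.
\]
Together with \eqref{eq:b} and $\|\pt_tb^<\|_{H^1}\les\lambda$, these inequalities yield
\begin{equation}\label{eq:coef}
 \{b\}_4+\{b^<\}_6+\{\nabla b^<\}_2\les1,\qquad
 \{b^>\}_2\les\lambda^{-1-\sigma},\qquad\{b^>\}_4\les\lambda^{-1/4-\sigma}.
\end{equation}
Also $q\in H^{1/4}$, and $\|q^>\|_{3/2}\les\lambda^{-1}$ because $\Delta q$ is a finite measure.

\smallskip\noindent\emph{Step 2: A first $L^4$ bound.}
By \eqref{eq:prod}, uniformly in time,
\begin{equation}\label{eq:crude}
 b\cdot\nabla v\in H^{s-3/2},\qquad(|b|^2+q)v\in H^{1/4}\cdot H^{s-1/12}\subset H^{s-4/3}.
\end{equation}
Hence $[\cL v_\nu]_2\les\nu^{3/2-s}$. Apply Lemma~\ref{lem:ST} to $v_\nu$ times a cutoff on the time scale $1/\lambda$. For $\nu\ge2$, this gives
\begin{equation}\label{eq:ST}
 [v_\nu]_4^2\les\nu^{-1/2}[v_\nu]_2\big([\cL v_\nu]_2+\lambda[v_\nu]_2\big).
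\end{equation}
It follows that $[v_\nu]_4\les\nu^{1/2-s}+\lambda^{1/2}\nu^{-1/4-s}$. Bernstein's inequality gives the alternative bound $[v_\nu]_4\les\nu^{3/4-s}$, which we use for $\nu\le\lambda^{1/2}$. Summation yields
\begin{equation}\label{eq:L4}
 \lambda[v^>]_4+[\nabla v_\sim]_4\les\lambda^{3/2-s},\qquad[\nabla v^<]_4\les\lambda^{3/2-s+\sigma}.
\end{equation}
For the last bound, we replace $s$ by $s'=s-\sigma\le\frac54$. The sum is then $O(\lambda^{3/2-s'}+\lambda^{7/8-s'/2})$, and the first term dominates.

\smallskip\noindent\emph{Step 3: An improved $L^4$ bound.}
Decompose
\begin{equation}\label{eq:para}
 P_\lambda(b\cdot\nabla v)=P_\lambda(b^<\cdot\nabla v_\sim)+T-P_\lambda\big((\dv b^>)v^>\big),
\end{equation}
where $T=P_\lambda(b^>\cdot\nabla v^<)+P_\lambda\dv(b^>v^>)$. The last term in \eqref{eq:para} is $O(\lambda^{-1})$ in $L^\infty_tL^2$, since $\dv b$ is smooth. From \eqref{eq:coef} and \eqref{eq:L4},
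\begin{equation}\label{eq:T}
 [T]_2\les\lambda^{5/4-s},\qquad[T]_{4/3}\les\lambda^{1/2-s}.
\end{equation}
Furthermore,
\[
 [b^<\cdot\nabla v_\sim]_2\le\{b^<\}_6\,[\nabla v_\sim]_2^{1/3}[\nabla v_\sim]_4^{2/3}\les\lambda^{4/3-s}.
\]
With \eqref{eq:v} and \eqref{eq:crude}, we obtain $[\cL v_\lambda]_2\les\lambda^{4/3-s}$. A second use of \eqref{eq:ST} gives
\begin{equation}\label{eq:L4b}
 [v_\lambda]_4+\lambda^{-1}[\nabla v_\lambda]_4\les\lambda^{5/12-s}.
\end{equation}

\smallskip\noindent\emph{Step 4: The equation at frequency $\lambda$.}
Let $\mathcal B=2ib^<\cdot\nabla+i\dv b^<$, which is a symmetric operator. We claim that
\begin{equation}\label{eq:vlam}
 \cL v_\lambda=\mathcal Bv_\lambda+r_1+r_2,\qquad[r_1]_{4/3}\les\lambda^{1/2-s},\qquad\|r_2\|_{L^\infty_tL^2}\les\lambda^{-1}.
\end{equation}
We put $P_\lambda g$ and the last term of \eqref{eq:para} into $r_2$. The term $T$ is covered by \eqref{eq:T}. The mean value formula in the kernel of $P_\lambda$ gives
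\[
 \big[P_\lambda(b^<\cdot\nabla v_\sim)-b^<\cdot\nabla v_\lambda\big]_{4/3}
 \les\lambda^{-1}\{\nabla b^<\}_2[\nabla v_\sim]_4\les\lambda^{1/2-s},
\]
and $(\dv b^<)v_\lambda$ obeys the same bound. By frequency support,
\[
 P_\lambda\big((|b|^2+q)v\big)=P_\lambda\big((|b|^2+q)v^>+b^>\cdot(b+b^<)v^<+q^>v^<\big).
\]
The norm $[\,\cdot\,]_{4/3}$ of the right side is at most a constant times
\[
 \big(\{b\}_4^2+\|q\|_2\big)[v^>]_4+\big(\{b^>\}_2\|b\|_{L^\infty_tL^6}+\|q^>\|_{3/2}\big)\|v^<\|_{L^\infty_tL^{12}}.
\]
Since $\|v^<\|_{12}\les\|v^<\|_{H^{3/2}}\les\lambda^{3/2-s}$, this is $O(\lambda^{1/2-s})$. The claim follows.

\smallskip\noindent\emph{Step 5: The virial estimate.}
Let $w=\tilde\chi v_\lambda$. The kernel of $P_\lambda$ decays rapidly, and $\tilde\chi=1$ near $\supp\chi$. So $w-v_\lambda$ and its time derivative are $O(\lambda^{-n})$ in $L^\infty_tH^n$ for every $n$. Thus $w$ satisfies \eqref{eq:L4b} and \eqref{eq:vlam}, with a modified $r_2$, and it is supported in $\BB_{5R}$.

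Let $\mathcal D=-i(x\cdot\nabla+\frac32)$. Then $i[-\Delta,\mathcal D]=-2\Delta$. The commutator $i[\mathcal B,\mathcal D]$ has the same form as $\mathcal B$, with $b^<$ replaced by $b^<-(x\cdot\nabla)b^<$. Consequently,
\[
 \Big|\frac d{dt}\langle w,\mathcal Dw\rangle-2\|\nabla w\|_2^2\Big|
 \les\int\big(|b^<|+|\nabla b^<|\big)|w||\nabla w|+\int|r_1+r_2|\big(|w|+|\nabla w|\big).
\]
Let $I$ be any interval of length $\lambda^{-23/24}$. By \eqref{eq:coef}, \eqref{eq:L4b} and \eqref{eq:vlam}, the averages over $I$ of the two terms on the right are $O(\lambda^{11/6-2s})$ and $O(\lambda^{23/12-2s})$. Since $|\langle w,\mathcal Dw\rangle|\les\lambda^{1-2s}$, we obtain
\[
 \frac1{|I|}\int_I\|\nabla w\|_2^2\,dt\les\lambda^{23/24+1-2s}+\lambda^{23/12-2s}\les\lambda^{2-2s-1/24}.
\]
By frequency localization, $\|w(t_1)\|_2^2\les\lambda^{-2s-1/24}$ for some $t_1\in I$.

As $\mathcal B$ is symmetric, $\frac d{dt}\|w\|_2^2=2\im\langle w,r_1+r_2\rangle$. So the variation of $\|w\|_2^2$ over $I$ is
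\[
 O\big(|I|\,\lambda^{11/12-2s}\big)=O(\lambda^{-2s-1/24}).
\]
The interval $I$ was arbitrary. Therefore $\|v_\lambda\|_{L^\infty_tL^2}\les\lambda^{-s-1/48}$, and summation over $\lambda$ proves the lemma.
\end{proof}

\appendix

\section{Weighted estimates and a restriction bound}\label{app:A}

We use the weight \eqref{eq:weight} and the notation of Section~\ref{sec:ucp}. Put $y=\nabla\varphi=x+10Re_3$, so that $6R\le|y|\le14R$ on $\BB_{4R}$. The first lemma is the classical Carleman estimate for a convex quadratic weight.

\begin{lemma}[Carleman estimates]\label{lem:carl}
Let $L$ be one of $i\pt_t+\Delta$, $-\pt_t^2+\Delta$ and $\Delta$. Let $g\in L^2_tH^1$ be supported in $\R\times S$, with $Lg\in L^2$. For the wave operator, assume also that $\pt_tg\in L^2$. Then, for $\tau\ge1$ and with norms in $L^2(\R\times\R^3)$,
\[
 \|e^{\tau\varphi}\nabla g\|+\tau\|e^{\tau\varphi}g\|\les\tau^{-1/2}\|e^{\tau\varphi}Lg\| .
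\]
For the wave operator, $\|e^{\tau\varphi}\pt_tg\|$ satisfies the same bound.
\end{lemma}

\begin{proof}
By mollification, we may assume that $g\in H^\infty(\R^4)$, with spatial support in $\BB_{4R}$. Let $z=e^{\tau\varphi}g$. Then $e^{\tau\varphi}Lg=(L_s+L_a)z$, where $L_s=L+\tau^2|y|^2$ is symmetric and $L_a=-\tau(2y\cdot\nabla+3)$ is antisymmetric. Their commutator is $-4\tau\Delta+4\tau^3|y|^2$. Hence
\[
 \|e^{\tau\varphi}Lg\|^2\ge4\tau\|\nabla z\|^2+4\tau^3\|yz\|^2,
\]
which gives the first assertion. For the wave operator, the real part of $\langle z,(L_s+L_a)z\rangle$ gives $\|\pt_tz\|^2\le\|\nabla z\|^2+\|z\|\,\|e^{\tau\varphi}Lg\|$. This proves the second assertion.
\end{proof}

\begin{lemma}[Weighted bounds for the conic kernel]\label{lem:cone}
For $g\in L^2_\loc(\R^3)$ supported in $K$, and uniformly in $\tau\ge1$,
\[
 \|e^{\tau\varphi}(k*g)\|_{L^2(S)}+\|e^{\tau\varphi}\nabla(k*g)\|_{L^2(S)}\les\|e^{\tau\varphi}g\|_{L^2(S)} .
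\]
\end{lemma}

\begin{proof}
Let $x\in S$, $z\in\Gamma$ and $x-z\in K$. Then $x-z\in S$. Since $y\cdot z\le-|z|$ on the convex set $S$, we have
\[
 -14R|z|\le\varphi(x)-\varphi(x-z)\le-|z| .
\]
The conjugated kernel of $k$ is therefore bounded by the integrable function $C|z|^{-2}e^{-|z|}$.

Each derivative of $k$ is the sum of a multiple of $\delta_0$ and a smooth homogeneous Calder\'on--Zygmund kernel. The truncations of this kernel to $|z|<1/\tau$ are uniformly bounded on $L^2$. For $x,x-z\in S$, the conjugated kernel differs from the truncation by at most $C|z|^{-3}\min\{\tau|z|,e^{-\tau|z|}\}$. The $L^1$ norm of this function is finite and independent of $\tau$.
\end{proof}

\begin{lemma}[A consequence of the restriction theorem]\label{lem:ST}
Suppose that $g,\cL g\in L^2(\R\times\R^3)$, and that the spatial frequencies of $g$ lie in $\nu/2\le|\xi|\le2\nu$. Then
\[
 \|g\|_{L^4_xL^2_t}^2\les\nu^{-1/2}\|g\|_{L^2_{t,x}}\|\cL g\|_{L^2_{t,x}} .
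\]
\end{lemma}

\begin{proof}
The Stein--Tomas theorem states that Fourier extension maps $L^2(S^2)$ boundedly into $L^4(\R^3)$, see \cite[Chapter IX]{St}. Let $f$ have frequencies in $\frac12\le|\xi|\le2$. Write $e^{it\Delta}f=\int e^{-itr^2}f^{(r)}\,dr$, where $f^{(r)}$ is the Fourier extension of $\hat f|_{|\xi|=r}$. Plancherel's theorem in $t$ and Minkowski's inequality give
\[
 \|e^{it\Delta}f\|_{L^4_xL^2_t}\les\|f^{(r)}\|_{L^2_rL^4_x}\les\|f\|_2 .
\]
By scaling, the constant at frequency $\nu$ is $C\nu^{-1/4}$. Now write $e^{-it\Delta}g(t)=\int e^{it\omega}f_\omega\,d\omega$. For every $\delta>0$,
\[
 \int\|f_\omega\|_2\,d\omega\les\delta^{1/2}\|g\|_{L^2}+\delta^{-1/2}\|\cL g\|_{L^2}.
\]
We apply the free estimate to each $f_\omega$ and optimize in $\delta$.
\end{proof}

\section{Existence of finite energy solutions}\label{app:B}

The following compactness construction is standard; compare \cite{GNS}. We include it because $V$ is unbounded.

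\begin{proposition}\label{prop:exist}
For every $p\in\cP$ and all initial data $(\psi,A,\pt_tA)(0)\in Y\times\dot H^1_\df\times L^2_\df$, there is a finite energy solution with $\cE(t)\le\cE(0)$ for all $t$.
\end{proposition}

\begin{proof}
Choose increasing finite-dimensional spaces $Y_n\subset C_c^\infty(\R^3;\mathbb C)$ and $X_n\subset C^\infty_{c,\df}$, whose unions are dense in $Y$ and $H^1_\df$. Let $\Pi_n$ and $\Pi_n'$ be the $L^2$-orthogonal projections onto them. Solve
\[
 i\pt_t\psi_n=\Pi_n(-D_n^2+V+\Phi_n)\psi_n,\qquad\pt_t^2A_n=\Pi_n'(\Delta A_n+j_n),
\]
with initial data which converge strongly to the given ones. These ordinary differential equations conserve $m$ and $\cE$. By \eqref{eq:apriori}, their solutions are global and uniformly bounded in $Y\times\dot H^1\times L^2$.

The pairings of $\psi_n$, $A_n$ and $\pt_tA_n$ with fixed elements of $Y_l$ or $X_l$ are uniformly Lipschitz in $t$ for $n\ge l$. The embeddings $Y\subset L^q$ and $\dot H^1\subset L^q_\loc$ are compact for $2\le q<6$. So a subsequence converges as in \eqref{eq:conv}. As in Lemma~\ref{lem:comp}, the limit satisfies \eqref{eq:S} and the energy inequality, and $\Box A$ is the divergence free part of $j$. Equation \eqref{eq:S} implies $\pt_t\rho+\dv j=0$. Hence this part equals $j-\nabla\pt_t\Phi$, which gives \eqref{eq:M}.
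\end{proof}

\begin{thebibliography}{99}

\bibitem{AFO} Z. Ammari, M. Falconi, M. Olivieri, Semiclassical analysis of quantum asymptotic fields in the Yukawa theory, arXiv:2111.03352.

\bibitem{BT} I. Bejenaru, D. Tataru, Global wellposedness in the energy space for the Maxwell--Schr\"odinger system, \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{Bl} E. Bl{\aa}sten, Nonradiating sources and transmission eigenfunctions vanish at corners and edges, \emph{SIAM J. Math. Anal.} 50 (2018).

\bibitem{BPS} E. Bl{\aa}sten, L. P\"aiv\"arinta, J. Sylvester, Corners always scatter, \emph{Comm. Math. Phys.} 331 (2014).

\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, \emph{Amer. J. Math.} 126 (2004).

\bibitem{CM} T. Chen, A. Mezher, Trapped bosons in mean field QED, nonlinear resonance cascades and dynamical BEC formation, arXiv:2604.11756.

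\bibitem{CM2} T. Chen, A. Mezher, Dynamical BEC formation and vanishing entropy for trapped bosons in non-relativistic QED via nonlinear resonance cascades, arXiv:2610.17923.

\bibitem{CG} G. M. Coclite, V. Georgiev, Solitary waves for Maxwell--Schr\"odinger equations, \emph{Electron. J. Differential Equations} (2004).

\bibitem{CKK} A. Comech, A. Komech, E. Kopylova, Attractors of Hamiltonian nonlinear partial differential equations, arXiv:2212.14152.

\bibitem{CuM} S. Cuccagna, M. Maeda, On small energy stabilization in the NLS with a trapping potential, \emph{Anal. PDE} 8 (2015).

\bibitem{DLZ} B. Dehman, G. Lebeau, E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, \emph{Ann. Sci. \'Ecole Norm. Sup.} 36 (2003).

\bibitem{GV} J. Ginibre, G. Velo, Long range scattering for the Maxwell--Schr\"odinger system with arbitrarily large asymptotic data, \emph{Hokkaido Math. J.} 37 (2008).

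\bibitem{GNS} Y. Guo, K. Nakamitsu, W. Strauss, Global finite-energy solutions of the Maxwell--Schr\"odinger system, \emph{Comm. Math. Phys.} 170 (1995).

\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{KT} H. Koch, N. Tzvetkov, On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$, \emph{Int. Math. Res. Not.} (2003).

\bibitem{K} A. I. Komech, On quantum jumps and attractors of the Maxwell--Schr\"odinger equations, \emph{Ann. Math. Qu\'ebec} 46 (2022); arXiv:1907.04297.

\bibitem{KK1} A. I. Komech, A. A. Komech, Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field, \emph{Arch. Ration. Mech. Anal.} 185 (2007).

\bibitem{KK2} A. I. Komech, A. A. Komech, Global attraction to solitary waves for Klein--Gordon equation with mean field interaction, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

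\bibitem{KS} A. Komech, H. Spohn, Long-time asymptotics for the coupled Maxwell--Lorentz equations, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{KSK} A. Komech, H. Spohn, M. Kunze, Long-time asymptotics for a classical particle interacting with a scalar wave field, \emph{Comm. Partial Differential Equations} 22 (1997).

\bibitem{MT} Y. Mao, Z. Tao, Localized initial data for Einstein equations, arXiv:2210.09437.

\bibitem{NW} M. Nakamura, T. Wada, Global existence and uniqueness of solutions to the Maxwell--Schr\"odinger equations, \emph{Comm. Math. Phys.} 276 (2007).

\bibitem{OT} S.-J. Oh, D. Tataru, The hyperbolic Yang--Mills equation for connections in an arbitrary topological class, \emph{Comm. Math. Phys.} 365 (2019).

\bibitem{RT} J. Rauch, M. Taylor, Potential and scattering theory on wildly perturbed domains, \emph{J. Funct. Anal.} 18 (1975).

\bibitem{RV} A. Ruiz, L. Vega, On local regularity of Schr\"odinger equations, \emph{Int. Math. Res. Not.} (1993).

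\bibitem{ST} J.-C. Saut, R. Temam, Generic properties of nonlinear boundary value problems, \emph{Comm. Partial Differential Equations} 4 (1979).

\bibitem{Sigal} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, \emph{Comm. Math. Phys.} 153 (1993).

\bibitem{Simon} B. Simon, Operators with singular continuous spectrum: I. General operators, \emph{Ann. of Math.} 141 (1995).

\bibitem{SW1} A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent. Math.} 136 (1999).

\bibitem{SW2} A. Soffer, M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, \emph{Rev. Math. Phys.} 16 (2004).

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007).

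\bibitem{Uh} K. Uhlenbeck, Generic properties of eigenfunctions, \emph{Amer. J. Math.} 98 (1976).

\bibitem{W} T. H. Wolff, A property of measures in $\R^N$ and an application to unique continuation, \emph{Geom. Funct. Anal.} 2 (1992).

\end{thebibliography}
\end{document}
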